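\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Os}{O^*}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\col}{\mathrm{col}}
\newcommand{\eps}{\varepsilon}

\title{PolarSplit:\\ Near-Optimal-Space Minimal Perfect Hashing with\\ Constant Query Time and Near-Linear Construction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A minimal perfect hash function (MPHF) assigns the numbers $1,\dots,n$ to a given set of $n$ keys. About $n\log_2e$ bits are necessary to describe one. ShockHash comes within $o(n)$ bits of this bound in exponential construction time. The method of Hagerup and Tholey has linear construction time and constant query time, but an overhead of $n/\mathrm{polylog}\,n$ bits. Consensus makes the overhead polynomially smaller, at the price of logarithmic query time and polynomially slower construction.

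We present PolarSplit. For every constant $\delta>0$, it uses $n\log_2e+O(n^{1/2+\delta})$ bits, answers queries in constant worst-case time, and is constructed in expected time $O(n^{1+\delta})$. It does not assume fully random hash functions. More generally, an overhead of $\eps\ge n^{-1/2+\delta}$ bits per key takes construction time $O(n/\eps^{\delta})$, still with constant query time.

PolarSplit samples a successful choice of seeds symbol by symbol and uses polar codes to pay only for the information in each symbol. Queries never decode these codes. All their intermediate values are stored explicitly, and the space for this is recovered by embedding other parts of the data structure in them.
\end{abstract}

\section{Introduction}

Let $S$ be a set of $n$ keys. A \emph{minimal perfect hash function} (MPHF) for $S$ is a function whose restriction to $S$ is a bijection onto $[n]=\{1,\dots,n\}$. Its values outside $S$ are arbitrary, so it can be much smaller than $S$. This makes MPHFs a standard way to index static tables and to replace long keys by short identifiers~\cite{survey}.

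For universes of size at least $n^2$, an MPHF needs $n\log_2e-O(\log n)$ bits~\cite{mehlhorn,fk}. We call the space beyond $n\log_2e$ the \emph{overhead}. The goal is to keep overhead, construction time and query time small at once.

Trying random functions until one is perfect takes about $e^n$ trials. Lehmann, Sanders and Walzer~\cite{shock} show that ShockHash achieves overhead $o(n)$ in expected time $O((e/2)^nn)$. The base has since been lowered to about $1.166$~\cite{bipartite}. Two methods reach overhead $o(n)$ in polynomial time with explicit rates. Hagerup and Tholey~\cite{ht} have optimal construction and query time, but their overhead is only about a logarithmic factor below $n$. Consensus~\cite{consensus} achieves overhead $O(\eps n)$ for all $\eps\ge n^{-3/7}$, with construction time $O(n/\eps)$ and query time $O(\log 1/\eps)$.

In this paper we describe \emph{PolarSplit}, which combines polynomially small overhead per key with constant query time and near-linear construction time. Table~\ref{tab} compares the bounds.

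\begin{table}[h]
\centering\small
\begin{tabular}{llllc}
\toprule
Method & Overhead in bits & Construction & Query & Ideal hashing\\
\midrule
ShockHash~\cite{shock} & $o(n)$ & $O((e/2)^nn)$ & $O(1)$ & assumed\\
Hagerup--Tholey~\cite{ht} & $O(n(\log\log n)^2/\log n)$ & $O(n)$ & $O(1)$ & no\\
Consensus~\cite{consensus} & $O(\eps n)$, $\eps\ge n^{-3/7}$ & $O(n/\eps)$ & $O(\log1/\eps)$ & assumed\\
PolarSplit & $O(\eps n)$, $\eps\ge n^{-1/2+\delta}$ & $O(n/\eps^\delta)$ & $O(1)$ & no\\
\bottomrule
\end{tabular}
\caption{Bounds for universes of size $n^{O(1)}$. Construction times are expectations, and $\delta>0$ is any constant.}\label{tab}
\end{table}

PolarSplit rests on three ideas. First, it splits the keys in a tree of constant depth, using a family of functions in which the fraction of successful members is known \emph{exactly}. We can therefore draw a uniformly random successful member, one symbol at a time. Second, we do this for many tree nodes in parallel and compress the symbols with polar codes, so that their total cost is essentially the logarithm of the inverse success probability. Third, we make the codes locally readable. Like ShockHash, which moves most of its description into a retrieval data structure, we let the stored bits come from solving equations rather than from trial and error. In our case the right-hand sides of the equations carry bits from other parts of the MPHF.

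Sections~\ref{s:prelim} and~\ref{s:related} cover tools and earlier work. Section~\ref{s:scheme} describes PolarSplit, and Section~\ref{s:store} explains how its symbols are stored. Section~\ref{s:analysis} proves the main result, Theorem~\ref{thm:main}. Section~\ref{s:tradeoff} derives the tradeoff, and Section~\ref{s:conclusion} lists what remains open.

\paragraph{Summary of Contributions.}
\begin{itemize}\itemsep0pt
\item An MPHF with overhead $O(n^{1/2+\delta})$, constant worst-case query time and expected construction time $O(n^{1+\delta})$, without idealized hash functions.
\item A tradeoff that improves on Consensus in construction time, query time and the range of $\eps$.
\item A way to store samples from given distributions at nearly their information cost, with constant-time access.
\end{itemize}

\section{Preliminaries}\label{s:prelim}

\paragraph{Model and Notation.}
We use a word RAM with words of $\Omega(\log n)$ bits, multiplication and division. The construction may draw random bits. Everything a query reads is counted as space. Keys are integers of size $n^{O(1)}$. Longer one-word keys can first be mapped injectively to $[n^2]$ by a universal hash function, which costs $O(1)$ more words.

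Logarithms are binary and $\lambda=\lceil\log n\rceil$. We fix a small constant $\alpha\le1/10$ with $1/\alpha$ an integer and assume that $n$ is large. We write $\Os(x)$ for $x\cdot n^{O(\alpha)}$, where the constant in the exponent is absolute. Other constants may depend on $\alpha$. For a distribution $\mu$ on $\{0,1\}^b$, let $\KL(\mu)=\sum_a\mu(a)\log(2^b\mu(a))$ be its divergence from the uniform distribution. We calculate with real numbers and show in Appendix~\ref{a:precision} that $O(\log n)$ bits of precision suffice.

\paragraph{Hash Functions.}
Christiani, Pagh and Thorup~\cite[Corollary~1]{cpt} give the following for any domain and range of size $n^{O(1)}$. One can select a family of functions that is $2\sqrt n$-independent with probability at least $1-1/n$. The family and a random member take $\Os(\sqrt n)$ bits and time to set up, and evaluation takes $O(1)$ time. All hash functions in Sections~\ref{s:scheme} to~\ref{s:analysis} are independent functions of this kind. We assume that the families are $2\sqrt n$-independent until the proof of Theorem~\ref{thm:main}.

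\paragraph{Predecessor Search.}
Given $r$ integers of $O(\log n)$ bits, a trie with fanout about $n^\alpha$ has constant depth. It finds predecessors in $O(1)$ time and takes $\Os(r)$ bits.

\paragraph{RecSplit.}
RecSplit~\cite{recsplit} divides a key set recursively into parts of prescribed sizes. Suppose a node has $M=km$ keys and each gets one of $k$ colors. The coloring is \emph{balanced} if each color occurs $m$ times. A uniformly random coloring is balanced with probability $p=M!/(m!^kk^M)$, so
\begin{equation}\label{eq:telescope}
\frac1p=\frac{M^M/M!}{(m^m/m!)^k}.
\end{equation}
Over a tree that splits $B$ keys down to single keys, the terms $\log(1/p)$ therefore add up to $\log(B^B/B!)\le B\log e$.

\paragraph{Consensus.}
Consensus~\cite{consensus} stores the seeds of many nodes as overlapping windows of one bit string. Each node adds only about $\log(1/p)$ new bits. We use this layout near the leaves.

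\paragraph{Polarization.}
For a distribution $\mu$ on one bit, let $z(\mu)=2\sqrt{\mu(0)\mu(1)}$. This is $0$ for a constant bit and $1$ for a uniform bit, and it is an upper bound on the entropy of $\mu$. For a random bit $X$ and side information $Y$, let $Z(X\mid Y)$ be the expectation of $z$ at the conditional distribution of $X$. Put $\varphi(z)=\min(z,1-z)^\alpha$.

Polar codes~\cite{arikan} use linear maps to push these values towards $0$ and $1$. The next lemma is a variant of results on large random kernels~\cite{gry,wd}. As we need inputs with different distributions, we prove it in Appendix~\ref{a:kernel}.

\begin{lemma}\label{lem:kernel}
There is a power of two $\ell=\ell(\alpha)$ with the following property. Let $(X_j,Y_j)$, $j\in[\ell]$, be independent, with $X_j$ a bit and $Y_j$ of finite range. Let $Z$ be the mean of the values $Z(X_j\mid Y_j)$. Let $G$ be an independent, uniformly random invertible $\ell\times\ell$ matrix over $\mathbb F_2$, and put $U=GX$ and $Z_i=Z(U_i\mid U_{<i},Y,G)$. Then
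\[
\sum_{i=1}^\ell\varphi(Z_i)\le\tfrac12\,\ell^{1/2+3\alpha}\varphi(Z).
\]
\end{lemma}

\section{More Related Work}\label{s:related}

\paragraph{Other Perfect Hash Functions.}
MorphisHash~\cite{morphis} reduces the space that ShockHash loses in each leaf. Hash-and-displace~\cite{chd} and its descendants have very fast queries, but a small overhead makes their search exponentially expensive. The survey~\cite{survey} compares these methods. Overheads below ours are possible with slower construction, as brute force shows.

\paragraph{Channel Simulation.}
Sending a sample from a distribution that only the sender knows is called channel simulation. Polar codes have been used for this by Sriramu, Barz, Polito and Wagner~\cite{sriramu}, following their use for lossy compression~\cite{ku}. See~\cite{rowan} for an extension to larger alphabets. In these schemes the receiver decodes a whole block, whereas our queries can afford only $O(1)$ steps.

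\paragraph{Storing Data Structures Together.}
Hu et al.~\cite{dict,retr} speed up retrieval queries by encoding the retrieval data structure jointly with an unrelated array. The guest bits of Section~\ref{s:store} apply their idea to the gates of a polar code.

\section{PolarSplit}\label{s:scheme}

\paragraph{Blocks and Pieces.}
Let $B$ be the largest power of two that is at most $\sqrt n$. We sort the keys and cut them into \emph{blocks} of $B$ keys. Each of the fewer than $B$ remaining keys is a block of its own and needs no further work. A query finds its block by predecessor search, which costs $\Os(\sqrt n)$ bits.

The blocks of size $B$ are grouped into $O(\log n)$ \emph{pieces}. These contain $1,2,4,\dots$ blocks for as long as possible. The remaining blocks are grouped by the binary expansion of their number, largest part first. Thus the number $\nu$ of keys in a piece is a power of two, and it is at most twice that of the preceding piece. Pieces are built one after another.

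\paragraph{Levels.}
Each block is split down to single keys in $O(1)$ levels, and the value of a key is the global index of its leaf. On a given level, a node has $M$ keys and $k=2^b$ children with $m=M/k$ keys each. Let $Q$ be the smallest power of two that is at least $\lambda^6$.
\begin{itemize}\itemsep0pt
\item \emph{Wide} levels reduce the node size from $B$ to $Q$, with $4\le k\le n^{\alpha^3}$.
\item \emph{Narrow} levels reduce it from $Q$ to $1$, with $2\le k\le\sqrt\lambda$.
\end{itemize}
Every level of every piece has its own hash functions. A key $x$ moves to the child with the color
\[
\col(x)=h(x,\sigma)\oplus d(x)\in\{0,1\}^b,
\]
where $h$ is a hash function, $\sigma$ is a seed of $O(\log n)$ bits, and $d(x)$ is an \emph{offset}.

\paragraph{Offset Tables.}
Let $c=3/\alpha$, and let $P$ be the smallest power of two that is at least $n^\alpha$. An offset table consists of $MP$ \emph{groups}. A group has $c$ lines of $P$ entries, each a $b$-bit symbol. So a table has $\Os(M)$ entries. A hash function assigns to each key a group and one entry in each line of that group. The offset $d(x)$ is the XOR of these $c$ entries.

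The assignment is \emph{regular} if, within every node, each group gets at most $c$ keys and each key has an entry that it shares with no other key. A given key has $c$ others in its group with probability at most $\binom Mc(MP)^{-c}\le P^{-c}$. If it has fewer, all its entries are shared with probability at most $(c/P)^c$. Both bounds are $O(n^{-3})$, so we can redraw the function until it is regular. Then a uniformly random table gives the keys independent uniform offsets.

\paragraph{Wide Levels.}
Let $K=2^\kappa$ be the smallest power of two that is at least $n^{4\alpha}$. Another hash function distributes the keys of a node over $R=2\lambda k+1$ \emph{rows}. For $j=1,\dots,2\lambda$ in this order, there are $k$ rows of probability $2^{-j}/k$ each. The last row has probability $2^{-2\lambda}$. A key's row is found in $O(1)$ time from the first one-bit of a hash value. Each row has its own offset table and its own $\kappa$-bit seed.

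On a wide level, a \emph{unit} is a single node. Its symbols are ordered as follows: the table of the first row, group by group, then the seed of that row, then the next row, and so on.

\paragraph{Narrow Levels.}
On a narrow level, a \emph{unit} consists of $Q$ consecutive nodes. Each node has one offset table. The balanced histogram is the most likely of at most $(M+1)^k$ histograms, so $1/p\le(M+1)^k=n^{o(1)}$. Put
\[
W=4\lambda,\qquad e_j=\kappa+\lceil j\log(1/p)\rceil,\qquad K_j=2^{e_j}p^j\in[K,2K)\qquad(j\in[Q]).
\]
The unit has one seed string of $e_Q$ bits. The seed of node $j$ is the \emph{window} of $W$ bits that ends at position $e_j$, padded with zeros on the left if necessary. Note that $e_1\le W$ and $e_j-e_{j-1}\le W$. The symbols are ordered as follows: the $Q$ tables, then the last window as one symbol, and finally the first $e_Q-W$ bits of the string. We call these bits the \emph{body}.

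\paragraph{Construction.}
A \emph{configuration} of a unit is a choice of all its symbols. It is \emph{valid} if all nodes of the unit get balanced colorings. For any fixed seeds, uniformly random tables give uniformly random colors. Hence the fraction of valid configurations is exactly $p$ on a wide level and exactly $p^Q$ on a narrow level.

The \emph{ideal process} draws a uniformly random valid configuration. By the same observation, it has the following property.
\begin{itemize}
\item[$(*)$] The seed bits are uniform, and each node gets a uniformly random balanced coloring. Seed bits, colorings, rows and the function $h$ are mutually independent.
\end{itemize}

The actual construction handles a piece level by level. On each level it treats all units in lockstep. In one step, it computes for every unit the distribution of the next symbol in the ideal process, given the unit's earlier symbols. It passes these distributions to a procedure from Section~\ref{s:store}, which chooses the symbols and stores them. Seeds and last windows go to Lemma~\ref{lem:dense}, and table entries go to Lemma~\ref{lem:sparse}. Finally, any body that makes the configuration valid is stored as it is.

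A query reads one seed and $c$ table entries per level. It remains to store these symbols compactly while keeping constant-time access.

\section{Storing Samples}\label{s:store}

A \emph{request} consists of distributions $\mu_1,\dots,\mu_N$ on $\{0,1\}^b$, where $N\le n$ is a power of two and $b=O(\log n)$. We answer it by choosing symbols $y_1,\dots,y_N$. The \emph{information} of the request and the \emph{worth} of the answer are
\[
I=\sum_t\KL(\mu_t),\qquad J=\sum_t\log\bigl(2^b\mu_t(y_t)\bigr).
\]
We do not need the $y_t$ to be independent. We call a procedure \emph{faithful} if
\[
\Pr[y_t=a]\le(1+n^{-3})^{Nb}\mu_t(a)\qquad\text{for all $t$ and $a$.}
\]
The factor is at most $2$. In particular, symbols of probability zero are never chosen.

The procedures also consume bits from an arbitrary given stream of \emph{guest bits}. They build a representation from which every $y_t$ and every consumed guest bit can be read in $O(1)$ time, without knowing the $\mu_t$. The \emph{demand} is the number of consumed guest bits. The \emph{net cost} is the size of the representation minus the demand. The \emph{excess} is the net cost minus $J$, or zero if this is negative. Throughout this section, $\tau=n^{-10}$.

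\begin{lemma}\label{lem:dense}
There is a faithful procedure with expected excess $\Os(\sqrt N)$ and demand $O(Nb\log n)$. It takes time $\Os(N)$, plus the time to compute $Nb$ probabilities of a bit of $\mu_t$ given the preceding bits.
\end{lemma}

\begin{proof}
It suffices to treat $b=1$. For larger $b$ we handle the bit positions in turn, using conditional distributions, and interleave the $b$ output arrays so that each $y_t$ is contiguous.

The procedure is recursive, and \emph{every call stores its output array explicitly}. Let $Z$ be the mean of the values $z(\mu_t)$ in a call. We use the first case that applies.
\begin{description}\itemsep0pt
\item[Uniform leaf, $1-Z\le\tau$.] The output consists of the next $N$ guest bits, all XORed with one stored random bit.
\item[Fixed leaf, $Z\le\tau$ or $N<\ell$.] We sample each $y_t$ from $\mu_t$.
\item[Branching call.] We cut the positions into $\ell$ chunks of equal length and shift each chunk cyclically by an independent random amount. For $t\in[N/\ell]$, let $X^t$ be the vector of the yet unknown bits at place $t$ of the shifted chunks. We regard its coordinates as independent, with the requested distributions. We draw a random invertible matrix $G$.

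For $i=1,\dots,\ell$, we take the next $N/\ell$ guest bits $g^i_t$ and make a recursive call that chooses the bits $(GX^t)_i\oplus g^i_t$. Their distributions are conditioned on $(GX^t)_{<i}$, which is known by then. After the last call, all $X^t$ are determined.
\end{description}

\emph{Access.} Each call stores its random choices and the locations of the relevant arrays. Guest bits are consumed in intervals, and we enter each interval in a predecessor structure. This takes $\Os(1)$ bits per call. A guest bit $g^i_t$ is the XOR of one bit of a child's array and at most $\ell$ bits of its parent's array. A guest bit of a uniform leaf is read directly. The recursion has depth at most $\log_\ell N$, which gives the bounds on demand and time.

\emph{Faithfulness.} In a uniform leaf, $1-z(\mu_t)\le n^{-9}$ for all $t$. Since $(2\mu_t(a)-1)^2=1-z(\mu_t)^2$, we get $2\mu_t(a)\ge1-n^{-4}$. Each output bit is uniform, so the leaf is faithful, and its worth is at least $-1$. Fixed leaves are faithful by definition. In a branching call, induction over the $\ell$ children shows that every value of a single vector $X^t$ has at most $(1+n^{-3})^N$ times its requested probability, given $G$ and the shifts.

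\emph{Number of calls.} Consider a branching call and a fixed $t$. Apply Lemma~\ref{lem:kernel} to $X^t$, with the shift of chunk $j$ as $Y_j$. The mean in that lemma is the value $Z$ of the call. Let $Z'_i$ be the value of the $i$-th child. By faithfulness and averaging over $t$, we have $\E Z'_i\le2Z_i$ and $\E(1-Z'_i)\le2(1-Z_i)$. Jensen's inequality gives $\E\varphi(Z_i')\le2\varphi(Z_i)$, so
\[
\E\sum_i\varphi(Z'_i)\le\ell^{1/2+3\alpha}\varphi(Z).
\]
A branching call has $\varphi(Z)\ge\tau^\alpha$. The expected number of branching calls at depth $d$ is thus at most $\tau^{-\alpha}\ell^{d(1/2+3\alpha)}$. Summing over $d$, we expect $\Os(\sqrt N)$ calls.

\emph{Excess.} A branching call and a uniform leaf each consume as many guest bits as their own array has. The net cost is therefore the total length of the fixed leaves, plus $\Os(1)$ per call. By the chain rule, the worth of a branching call is the sum of the worths of its children. The length of a fixed leaf exceeds its worth by $\sum_t\log(1/\mu_t(y_t))\ge0$. The expectation of this sum is the total entropy of the leaf, which is at most $NZ\le\ell$. So the expected excess is $\Os(1)$ per call.
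\end{proof}

The offset tables have more than $n$ entries in total, and they are spread over many requests. Lemma~\ref{lem:dense} is too expensive for them. We will see, however, that they carry little information. The next lemma exploits this.

\begin{lemma}\label{lem:sparse}
For explicitly given distributions with $2^b\le n^{\alpha^3}$, there is a faithful procedure with expected excess $\Os(\sqrt{1+I})$, expected demand $O(n^{2\alpha}I)+\Os(1)$ and time $\Os(N)$.
\end{lemma}

\begin{proof}
Let $f$ be the largest power of two that is at most $n^{\alpha^2/2}$, and note that $2^b\le f$. We recurse again, but now branching calls store no array.
\begin{description}\itemsep0pt
\item[Empty leaf, $I\le\tau$.] All $y_t$ equal one stored, uniformly random symbol.
\item[Dense leaf, $I\ge n^{-\alpha}N$ or $N<f$.] We use Lemma~\ref{lem:dense}.
\item[Branching call.] We cut the positions into $f$ randomly shifted chunks and form vectors $X^t=(X_1,\dots,X_f)$ as before. The children choose $X_1\oplus X_f,\dots,X_{f-1}\oplus X_f$ and finally $X_f$, each conditioned on the earlier ones.
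\end{description}
The depth is $O(1)$, and a symbol is the XOR of at most two symbols of the children. Hence access takes $O(1)$ time. In an empty leaf, Pinsker's inequality gives $2^b\mu_t(a)\ge1-n^{-4}$, so the leaf is faithful and has worth at least $-1$. Faithfulness and additivity of the worth carry over to branching calls as before.

Let $I_1,\dots,I_f$ be the information of the children of a branching call. By the chain rule and faithfulness,
\begin{equation}\label{eq:infosum}
\E\sum_{i\le f}I_i\le2I.
\end{equation}
We show that the first $f-1$ children get very little of this. Write $\chi^2(\mu)=\sum_{\xi\ne0}\hat\mu(\xi)^2$, where $\hat\mu(\xi)=\sum_a(-1)^{\langle\xi,a\rangle}\mu(a)$. Then $\KL(\mu)\le2\chi^2(\mu)$, and $\chi^2(\mu)\le2^{b+1}\KL(\mu)$ by Pinsker's inequality. Let $\chi_j$ be the mean of $\chi^2$ over chunk $j$. We have
\[
\chi:=\sum_j\chi_j\le2f^2I/N\le2f^2n^{-\alpha}\le1.
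\]
A nontrivial character of the differences $(X_i\oplus X_f)_{i<f}$ is a character of $X^t$ that involves at least two coordinates. The shifts are independent, so the expected $\chi^2$ of the differences is at most $\prod_j(1+\chi_j)-1-\chi\le\chi^2$. With the chain rule and faithfulness, we obtain
\[
\E\sum_{i<f}I_i\le2\cdot\frac Nf\cdot2\Bigl(\frac{2f^2I}N\Bigr)^2\le16f^3n^{-\alpha}I\le n^{-\alpha/2}I.
\]
Jensen's inequality now gives $\E\sum_{i\le f}I_i^\alpha\le(2I)^\alpha+fn^{-\alpha^2/2}I^\alpha\le3I^\alpha$. A branching call has information above $\tau$, and the depth is constant. So the expected number of calls is $O(1+f(I/\tau)^\alpha)=\Os(1)$.

By \eqref{eq:infosum}, the dense leaves have expected total information $O(I)$. Their expected total length is therefore $O(n^\alpha I)+\Os(1)$, which gives the demand. By the Cauchy--Schwarz inequality, the square roots of their lengths have expected sum $\Os(\sqrt{1+I})$, which gives the excess.
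\end{proof}

\section{Analysis}\label{s:analysis}

We first bound the information in the offset tables, then the time to compute the requests, and then add up the costs. It is enough to study a single unit in the ideal process, for the following reason.

\begin{lemma}\label{lem:ideal}
The construction always produces valid configurations. The total worth of a piece with $\nu$ keys is at most $\nu\log e$. The expectation of any nonnegative function of a unit's hash functions and symbols, other than its body, is at most twice that in the ideal process.
\end{lemma}

\begin{proof}
Here the worth of a body is defined as for any other symbol. Only symbols of positive conditional probability are chosen, so the configuration is valid. The conditional probabilities of a unit's symbols multiply to one over the number of valid configurations. Their worths thus add up to exactly $\log(1/p)$ per node, and \eqref{eq:telescope} gives the second claim. The requests of a level have at most $n^2$ output bits in total. By faithfulness, each sequence of symbols of a unit has at most $(1+n^{-3})^{n^2}\le2$ times its ideal probability, given the hash functions.
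\end{proof}

The \emph{table information} of a unit is the sum of $\KL(\mu)$ over the conditional distributions $\mu$ of its table entries. For a run of consecutive entries, the chain rule says that this sum has the same expectation as the logarithm of their joint conditional density. Densities are always taken with respect to the uniform distribution.

\begin{lemma}\label{lem:wide}
On a wide level, the expected table information of a unit in the ideal process is $O(R/K)$.
\end{lemma}

\begin{proof}
We show that each row contributes $O(1/K)$. Let the row contain the keys $x_1,\dots,x_s$, and let $r$ be the number of keys in this row and all later rows. For a sequence $a$ of $s$ colors, let $L(a)$ be $k^s$ times the probability that the row gets these colors, given the colors of the earlier rows. The conditional density of the row's table is $\frac1K\sum_\sigma L(a_\sigma)$, where $a_\sigma$ is the color sequence produced by the table and the seed $\sigma$.

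Let $\sigma^*$ be the seed that is actually chosen, and put $L=L(a_{\sigma^*})$. For $\sigma\ne\sigma^*$, the key $x$ has color $\col(x)\oplus h(x,\sigma^*)\oplus h(x,\sigma)$ in $a_\sigma$. By $(*)$, the sequence $a_\sigma$ is uniform given all rows, colors and seeds. So $L(a_\sigma)$ has conditional expectation $1$. By Jensen's inequality, the row contributes at most $\E\log(1+L/K)$.

Always $L\le k^s$. The last row has $\E s\le1/n$, so it contributes $O(1/K)$. Any other row has $\E s\le m/2$, and $m\ge\lambda^6$. By a Chernoff bound, $s>m$ has probability at most $e^{-m/6}$, which is negligible. It remains to show that $\E[L\cdot\mathbf 1_{s\le m}]=O(1)$.

Fix the rows, with $s\le m$. Draw $x_1',\dots,x_s'$ without replacement from the $r$ keys. Then
\[
L=k^s\Pr_{x'}\bigl[\col(x'_i)=\col(x_i)\text{ for all }i\bigr].
\]
For fixed $x'$, this event involves $t\le2m\le M/2$ keys. A random balanced coloring gives $t$ keys any prescribed colors with probability at most
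\[
\prod_{i=0}^{t-1}\frac{m-\lfloor i/k\rfloor}{M-i}\le k^{-t}\prod_{i=0}^{t-1}\Bigl(1+\frac k{M-i}\Bigr)\le e^4k^{-t}.
\]
At the cost of a factor $e^4$, we may thus treat the colors as independent and uniform. The arcs $x_i\to x'_i$ form disjoint paths and some number $C$ of cycles, including loops. For independent colors, the event has probability $k^{C-s}$. If the $x_i'$ are drawn in turn, exactly one of the $r-i+1$ choices for $x'_i$ closes a cycle. Therefore
\[
\E[L\mid\text{rows}]\le e^4\,\E k^C=e^4\prod_{i=0}^{s-1}\Bigl(1+\frac{k-1}{r-i}\Bigr)=e^4\binom{r+k-1}s\Big/\binom rs.
\]
Given $r$, the number $s$ is binomial with parameters $r$ and $\theta$. Here $\theta\le1/k$, because a row of probability $2^{-j}/k$ is followed by rows of total probability at least $2^{-j}$. Hence
\[
\E[L\cdot\mathbf 1_{s\le m}\mid r]\le e^4\sum_s\binom{r+k-1}s\theta^s(1-\theta)^{r-s}\le e^4(1-\theta)^{-(k-1)}\le e^5.\qedhere
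\]
\end{proof}

On a narrow level, let $V_j$ be the set of strings of length $e_j$ that give balanced colorings to the nodes $1,\dots,j$, for the chosen tables. Let $A\ge1$ be the number of strings in $V_Q$ that end in the chosen last window. A body costs exactly $\log A$ bits more than its worth.

\begin{lemma}\label{lem:narrow}
On a narrow level, the ideal process has $\E|V_j|\le K_j+3Q$ for all $j$ and $\E A\le1+n^{-2}$. The expected table information of a unit is $O(Q/K)$.
\end{lemma}

\begin{proof}
Fix the chosen string $\sigma^*$ and the colorings. Say that a string \emph{meets} $\sigma^*$ at $i$ if their $i$-th windows agree. In that case it balances node $i$. Otherwise it gives node $i$ fresh uniform colors, by $(*)$. This argument uses $h$ on at most $2QM\le2\sqrt n$ inputs. So a string of length $e_j$ lies in $V_j$ with probability $p^a$, where $a$ is the number of indices $i\le j$ at which it does not meet $\sigma^*$.

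Let $A_j$ be the expected number of strings in $V_j$ that meet $\sigma^*$ at $j$. Then $A_1=1$. For $j>1$, we classify these strings by their previous meeting.
\begin{itemize}\itemsep0pt
\item If it is at $j-1$, the new bits are forced. These strings contribute $A_{j-1}$.
\item If it is at $i<j-1$, then $e_j-W>e_i$, since otherwise windows $i$ and $j$ would cover window $j-1$. There are $e_j-e_i-W$ free bits. The contribution is at most
\[
A_i2^{e_j-e_i-W}p^{j-i-1}=A_i\frac{K_j}{K_i}\frac{2^{-W}}p\le n^{-3}A_i.
\]
\item If there is none, then likewise $e_j>W$, and the contribution is at most $K_j2^{-W}/p\le n^{-3}$.
\end{itemize}
Thus $A_j\le A_{j-1}+n^{-3}(1+\sum_{i<j}A_i)$. As $Q$ is polylogarithmic, induction gives $A_j\le1+n^{-2}$ for all $j\le Q$. This bounds $\E A$. Classifying all strings of $V_j$ by their last meeting, we get
\[
\E|V_j|\le K_j+\sum_{i\le j}A_iK_j/K_i\le K_j+3Q.
\]
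The joint density of the $Q$ tables is $|V_Q|/K_Q$. By Jensen's inequality, its expected logarithm is at most $\log(1+3Q/K)$.
\end{proof}

\begin{lemma}\label{lem:time}
The conditional distributions of a unit can be computed in expected time $\Os(1)$ per symbol.
\end{lemma}

\begin{proof}
The conditional probability of a symbol is proportional to the probability that a uniformly random completion of the configuration is valid. Suppose some keys of a node are colored, and color $j$ is still needed $r_j$ times. Uniform colors for the other keys succeed with probability
\[
\Phi(r_1,\dots,r_k)=\frac{(\sum_jr_j)!}{k^{\sum_jr_j}\prod_jr_j!},
\]
or zero if some $r_j$ is negative. A table of factorials gives $\Phi$ in $\Os(1)$ time.

Consider a table entry on a wide level. For each of the $K$ seeds of the current row, we maintain the numbers $r_j$ left by the earlier rows and by the completed groups of this row. The current group has at most $c$ keys, which read at most $c^2$ entries. We enumerate the seed and the values of those entries that are still open. These are at most $Kk^{c^2}\le Kn^{9\alpha}$ choices. The keys of later groups and rows have independent uniform colors, so the desired probability is the mean of $\Phi$ over these choices. Once the table is complete, the same values of $\Phi$ give the distribution of the seed.

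For node $j$ on a narrow level we do the same, with the $K$ seeds replaced by all extensions of strings in $V_{j-1}$ to length $e_j$. Here $V_0$ contains only the empty string. The later nodes contribute a common factor $p^{Q-j}$. When the table is complete, the successful extensions form $V_j$. By Lemmas~\ref{lem:ideal} and~\ref{lem:narrow}, the expected number of extensions is $\Os(1)$. The last window and the body are obtained from the list $V_Q$.
\end{proof}

\begin{lemma}\label{lem:piece}
For any stream of guest bits, a piece with $\nu$ keys has net cost at most $\nu\log e+X$ for some $X\ge0$ with $\E X=\Os(\sqrt n)$. Its expected demand is $O(\nu/\lambda^2)+\Os(\sqrt n)$, and its expected construction time is $\Os(\nu)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:ideal}, it suffices to bound the excess, demand and time of one level. Its hash functions and a directory of its requests take $\Os(\sqrt n)$ bits.

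There are $\Os(M)$ requests for table entries. By Lemmas~\ref{lem:ideal}, \ref{lem:wide} and~\ref{lem:narrow}, and since $R\le n^\alpha$, their expected total information is $O(\nu n^{-3\alpha}/M)$. Lemma~\ref{lem:sparse} and the Cauchy--Schwarz inequality bound their expected total excess by
\[
\Os\Bigl(\sqrt{M(M+n/M)}\Bigr)=\Os(\sqrt n),
\]
because $M\le\sqrt n$. Their expected demand is $O(\nu n^{-\alpha})+\Os(\sqrt n)$.

There are $\Os(1)$ requests for seeds or last windows, each with expected excess $\Os(\sqrt n)$ by Lemma~\ref{lem:dense}. On a wide level their demand is $O(R\cdot(\nu/M)\lambda^2)=O(\nu\lambda^3/m)$. On a narrow level it is $O(\nu\lambda^2/Q)$. Both are $O(\nu/\lambda^2)$. The bodies have expected total excess $O(1)$ by Lemma~\ref{lem:narrow}.

The level has $\Os(\nu)$ symbols, so Lemma~\ref{lem:time} and the two storage lemmas give the time bound.
\end{proof}

We can now prove the main result. The remaining step is to find guest bits that are needed anyway and that a query touches only rarely.

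\begin{theorem}\label{thm:main}
Let $\delta>0$ be a constant. For every set of $n$ keys from a universe of size $n^{O(1)}$, an MPHF with $n\log_2e+O(n^{1/2+\delta})$ bits and $O(1)$ query time can be constructed in expected time $O(n^{1+\delta})$. The bounds on space and query time hold in the worst case, and the space includes all hash functions and tables.
\end{theorem}

\begin{proof}
\emph{Guest bits.} Concatenate the bodies of the last level of a piece. Every $\lambda$-th bit of this string goes into the guest stream of the next piece. The stream is padded with zeros, and the first piece gets only zeros. We remove these bits from the bodies and keep those that are not consumed in a plain array.

On the last level $M=k$, so $1/p=k^k/k!\ge2^{k/2}$. A body there has at least $Qk/2-W\ge Qk/4$ bits. A piece with $\nu$ keys, other than the first, is therefore offered at least $\lfloor\nu/(8\lambda)\rfloor$ guest bits before the padding starts.

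\emph{Construction.} We build each piece by repeated attempts with fresh randomness. An attempt is abandoned if its time, its demand, or its net cost beyond $\nu\log e$ exceeds five times the bound in Lemma~\ref{lem:piece}. Its $O(1)$ hash families are all $2\sqrt n$-independent with probability $1-o(1)$. By Markov's inequality, the attempt succeeds with probability at least $2/5-o(1)$. A completed attempt is correct even if some family is bad, since we check regularity and choose only valid configurations. The expected total time is $\Os(n)$.

\emph{Space.} The total size of the pieces is the sum of their net costs plus the number of padding zeros consumed. The offered guest bits cover the $O(\nu/\lambda^2)$ term of the demand, and the first piece has only $B$ keys. So each piece consumes $\Os(\sqrt n)$ padding zeros. There are $O(\log n)$ pieces, and the total space is $n\log e+\Os(\sqrt n)$.

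\emph{Queries.} A query finds its block and visits $O(1)$ levels. On each level it evaluates $O(1)$ hash functions and reads $c$ table entries and one seed. On a narrow level, the seed is assembled from the body and the last window, using a stored table of the $e_j$. A window of $4\lambda$ bits contains at most four guest bits. Each is recovered in $O(1)$ time from arrays of the next piece. These arrays are stored plainly, so no further indirection occurs.

Choosing $\alpha$ small enough in terms of $\delta$ completes the proof.
\end{proof}

\section{Trading Space for Construction Time}\label{s:tradeoff}

If a larger overhead is acceptable, we can apply PolarSplit to small buckets.

\begin{corollary}
Let $\delta>0$ be a constant and $n^{-1/2+\delta}\le\eps\le1$. An MPHF with $n\log_2e+O(\eps n)$ bits and $O(1)$ worst-case query time can be constructed in expected time $O(n/\eps^\delta)$.
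\end{corollary}

\begin{proof}
For $\eps\ge\lambda^{-1/2}$, use the method of Hagerup and Tholey~\cite{ht}, whose bounds are stated in Table~\ref{tab}. For $\eps\le n^{-1/4}$, use Theorem~\ref{thm:main} with $\delta/4$.

Otherwise let $\beta=\eps^{-4}\in[\lambda^2,n]$. Distribute the keys over $\lceil n/\beta\rceil$ buckets with a universal hash function, redrawn until the bucket sizes satisfy $\sum_in_i^2=O(n\beta)$. Map each bucket injectively to $[n_i^2]$ with another universal function, and apply Theorem~\ref{thm:main} with $\delta/4\le1/4$. That function, a pointer and a prefix sum take $O(\log n)$ bits per bucket. By concavity, the overhead is
\[
O\Bigl(\sum_in_i^{3/4}+\frac{n\log n}\beta\Bigr)=O(n\beta^{-1/4})=O(\eps n).
\]
The time is $O(\sum_in_i^{1+\delta/4})=O\bigl(n(\sum_in_i^2/n)^{\delta/4}\bigr)=O(n/\eps^\delta)$.
\end{proof}

\section{Conclusion and Future Work}\label{s:conclusion}

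PolarSplit shows that an overhead of $n^{1/2+\delta}$ bits is compatible with constant query time and near-linear construction time. The result is theoretical. Its constants grow quickly as $\delta$ decreases, and we have not implemented it.

The ideal result would have overhead $O(\log n)$, constant query time and linear construction time. We do not reach it, and we know of no lower bound that rules it out. The exponent $1/2$ enters our proof through Lemma~\ref{lem:dense}, and again through the balance between the number of blocks and the number of requests per level. Both would have to be improved. A more modest question is whether the factor $n^\delta$ in the construction time can be removed while the overhead stays at $n^{1-\Omega(1)}$.

\appendix

\section{Polarization Speed}\label{a:kernel}

\begin{proof}[Proof of Lemma~\ref{lem:kernel}]
We take $\ell$ large in terms of $\alpha$. For $d\ne0$, the vector $Gd$ is uniform among the nonzero vectors, so its first $i$ coordinates vanish with probability at most $2^{-i}$.

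Let $\pi$ be the joint distribution of $(G,Y,U_{\le i})$. Let $\pi'$ be the same with $U_i$ flipped, and let $\omega$ be the distribution in which $U_{\le i}$ is replaced by independent uniform bits. Then $Z_i=\sum\sqrt{\pi\pi'}$. Since $\omega$ is invariant under the flip, the triangle inequality gives
\begin{equation}\label{eq:hellinger}
1-Z_i=\tfrac12\sum(\sqrt\pi-\sqrt{\pi'})^2\le\min\Bigl(\|\pi-\omega\|_1,\ 2\sum\frac{(\pi-\omega)^2}\omega\Bigr).
\end{equation}

\emph{Case 1: $Z\le1/(2\ell)$.} Fix $G$. As the square root is subadditive, the contribution to $Z_i$ is at most
\[
\sum_d\sum_{x,y}\sqrt{\Pr[X=x,Y=y]\Pr[X=x\oplus d,Y=y]}=\sum_d\prod_{j:d_j=1}Z(X_j\mid Y_j),
\]
where $d$ ranges over the nonzero vectors with $(Gd)_{<i}=0$. Averaging over $G$ and using the inequality of arithmetic and geometric means, we get
\[
Z_i\le2^{1-i}\bigl((1+Z)^\ell-1\bigr)\le2^{2-i}\ell Z.
\]
Summing a geometric series gives $\sum_i\varphi(Z_i)=O(\ell^\alpha)\varphi(Z)$.

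\emph{Case 2: $1-Z\le1/(2\ell)$.} Put $\gamma_j=\E\bigl[\E[(-1)^{X_j}\mid Y_j]^2\bigr]$. The squared bias of a bit is $1-z^2\le2(1-z)$, so $\gamma_j\le2(1-Z(X_j\mid Y_j))$. By Parseval's identity,
\[
\sum\frac{(\pi-\omega)^2}\omega=\E_G\sum_\xi\prod_{j:\xi_j=1}\gamma_j,
\]
where $\xi$ ranges over the nonzero vectors spanned by the first $i$ rows of $G$. A fixed $\xi\neq0$ lies in this span with probability at most $2^{i-\ell}$. By \eqref{eq:hellinger},
\[
1-Z_i\le2^{1+i-\ell}\bigl((1+2(1-Z))^\ell-1\bigr)\le2^{3+i-\ell}\ell(1-Z).
\]
Again $\sum_i\varphi(Z_i)=O(\ell^\alpha)\varphi(Z)$.

\emph{Case 3: $\varphi(Z)\ge(2\ell)^{-\alpha}$.} Let $\iota$ be minus the logarithm of the conditional probability of $X$ given $Y$. Put $H=\E\iota$ and $\Delta=\ell^{1/2+\alpha}$. The variable $\iota$ is a sum of $\ell$ independent nonnegative terms, each of which exceeds $t$ with probability at most $2^{1-t}$. By the Marcinkiewicz--Zygmund inequality, $\E|\iota-H|^{2r}=O(\ell^r)$ for every constant $r$. Hence $\eta:=\Pr[|\iota-H|>\Delta]\le\ell^{-3/\alpha}$.

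Suppose $i\ge H+2\Delta+1$. Given $Y$, at most $2^{H+\Delta}$ vectors have $\iota\le H+\Delta$. Each of them other than $X$ is consistent with $U_{<i}$ with probability at most $2^{1-i}$. So $U_i$ can be guessed with error probability at most $\eta+2^{-\Delta}$. By Jensen's inequality, $Z_i\le2\sqrt{\eta+2^{-\Delta}}$.

Suppose $i\le H-2\Delta$. Outside an event of probability $\eta$, the conditional probability of $X$ is at most $2^{\Delta-H}$. The first $i$ rows of $G$ form a universal hash function. The leftover hash lemma and \eqref{eq:hellinger} give $1-Z_i\le2\eta+2^{-\Delta/2}$.

In both ranges $\varphi(Z_i)\le1/\ell$. At most $4\Delta+2$ indices remain, so
\[
\sum_i\varphi(Z_i)\le4\Delta+3=O(\ell^{1/2+2\alpha})\varphi(Z).
\]
In all three cases the claim follows for large $\ell$.
\end{proof}

\section{Numerical Precision}\label{a:precision}

Queries use only integers, and the $e_j$ can be computed exactly in polylogarithmic time. During construction, we store probabilities as floating-point numbers with $C\lambda$ bits for mantissa and exponent, where $C$ is a large constant. All probabilities arise by adding, multiplying and dividing nonnegative numbers. Zeros are therefore exact, and no cancellation occurs. Nonzero probabilities are at least $2^{-n^{O(1)}}$, so the exponents fit.

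The distributions of each request are computed afresh from integer counts, with relative error $n^{O(1)}2^{-C\lambda}$. In a branching call with $a\in\{\ell,f\}$ children, a child's probability is a quotient of two sums of products of $a$ given probabilities. This multiplies the relative error by at most $3a$, apart from new rounding errors. The depth is at most $\log_an$, so the error grows only polynomially. For large $C$, every probability is known up to relative error $n^{-20}$.

The tests on $Z$ and $I$ are then correct up to a factor of two in their thresholds, which affects only constants. To sample a bit in a fixed leaf, we round a lower bound on the smaller probability down to a multiple of $2^{-10\lambda}$ and give the remaining mass to the other outcome. No probability grows by more than a factor $1+n^{-3}$, as faithfulness requires. The analysis refers to the exact distributions throughout and remains valid.

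\end{document}
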